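\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\done}{\hfill $\blacksquare$ \bigskip}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Sharp bounds for rich lines in grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Call a line {\it $k$-rich} in a grid $A\times B$ if it contains at least $k$
points of the grid. Motivated by Elekes's proof \cite{elekes} of the
sum-product theorem, Borenstein and Croot \cite{BC} established the following.

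\begin{theorem} \label{BC_theorem}
To each $\eps>0$ there corresponds a $\delta>0$ with this property. If $n$ is
large and $A,B\subset\R$ have size $n$, then the $n^{1-\delta}$-rich lines of
$A\times B$ do not include $n^\eps$ parallel classes, with different slopes,
of more than $n^\eps$ lines each.
\end{theorem}

They also stated a form of a conjecture of Solymosi, according to which there
cannot even be $n^\eps$ such lines in {\it general position} (no two parallel,
no three concurrent). This was proved by Amirkhanyan, Bush, Croot and Pryby
\cite{ABCP}. Neither paper gives an explicit $\delta$.

Let $R(n,\alpha)$ be the largest number of lines in general position that can
be $\alpha n$-rich in an $n\times n$ grid in $\C^2$. The best bounds we know of
are Murphy's \cite{murphy}. He showed that one can take
$\delta=2^{-O(1/\eps)}$ above, and that for fixed $\alpha$ and along a sequence
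of $n$,
$$
\sqrt{\frac{\log n}{\log\log n}}\ \ll_\alpha\ \log R(n,\alpha)\ \ll_\alpha\
\frac{\log n}{\log\log n},
$$
the upper bound holding for all large $n$.

Here we find the order of magnitude of $\log R(n,\alpha)$, uniformly in
$\alpha\le 1/2$. It is
$$
\Lambda(n,\alpha)\ :=\ (\log n)^{2/3}\,(\log(2/\alpha))^{1/3}.
$$
Our main theorem gives the upper bound, in a stronger form.

\begin{theorem} \label{main_theorem}
There is an absolute constant $C$ for which the following is true. Let
$2/n\le\alpha\le1$, let $A,B\subset\C$ have size $n$, and let $L$ be a set of
lines such that
\bigskip

$\bullet$ the lines have distinct slopes, and each is $\alpha n$-rich in
$A\times B$; and,

$\bullet$ $\log|L|\ \geq\ C\Lambda(n,\alpha)$.
\bigskip

\noindent Then at least $2^{-40}\alpha^{14}|L|$ of the lines pass through one
point.
\end{theorem}

The threshold is best possible, already over the reals.

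\begin{theorem} \label{lower_theorem}
There is an absolute constant $c>0$ such that, for all large $n$ and all
$2/n\le\alpha\le1/2$, there are sets $A,U,V\subset\R$ with
$$
|A|=n,\qquad \log|U|\ \ge\ c\Lambda(n,\alpha),\qquad |V|\ \ge\ |U|^2,
$$
for which every line $y=ux+b$, $u\in U$, $b\in V$, is $\alpha n$-rich in
$A\times A$.
\end{theorem}

\begin{corollary} \label{the_corollary}
For large $n$ and $2/n\le\alpha\le1/2$ we have
$$
\log R(n,\alpha)\ \asymp\ (\log n)^{2/3}(\log(1/\alpha))^{1/3},
$$
and the same holds for real grids. For small $\eps$, the supremum of the
admissible $\delta$, both in Theorem \ref{BC_theorem} and in its general
position form, is $\asymp\eps^3$.
\end{corollary}

Indeed, lines in general position satisfy either $\log|L|<C\Lambda$ or
$2^{-40}\alpha^{14}|L|\le2$, and $\log(2/\alpha)\le\Lambda$. Also, from $M$
parallel classes of $M^2$ lines each, one can greedily pick $M$ lines in
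general position, since each earlier intersection point rules out only one line
of the next class. The corollary follows from these two observations, on taking
$\alpha=n^{-\delta}$ for its second part.

\subsection{Remarks}

There are two further consequences. First, by considering a maximal subfamily
in general position, one sees that the $\alpha n$-rich lines of a grid split
into $e^{O(\Lambda)}$ families, each parallel or concurrent. Second, applying
the upper bound to the lines $y=c(x-b)$ in the grid $(A+B)\times AC$ gives
$$
|A+B|+|AC|\ \gg\ |A|^{1+c_0\eps^3}\qquad
(A,B,C\subset\C,\ \ |B|,|C|\ge|A|^\eps,\ \ \eps\le1)
$$
for $A$ large, with $c_0>0$ absolute. In \cite{murphy} and \cite{shkredov} the
gain in the exponent is exponentially small in $1/\eps$. We do not claim that
$\eps^3$ is optimal in this last inequality. We also say nothing about finite
fields, which \cite{murphy} covers.

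The earlier proofs compose the rich lines with themselves repeatedly, squaring
$\alpha$ each time. We instead move to a number field and use heights. Several
ingredients have antecedents. Producing parallel lines by composition is a
theme of \cite{ABCP}. Lemma \ref{potential_lemma} is a form of the energy
argument used to count and equidistribute points of small height \cite{LM,FRL}.
Lower bounds for the entropy of sums in terms of heights occur in work of
Breuillard and Varj\'u \cite{BV}. The passage from (\ref{regular}) to
(\ref{correlation}) is classical \cite{AG}. The construction for Theorem
\ref{lower_theorem} combines Murphy's idea of using F\o lner sets with the
boxes of units and integers by which Bloom, Sawin, Schildkraut and Zhelezov
\cite{BSSZ} disproved the sum-product conjecture over $\R$.

\section{Proof of the main theorem}

We discard the horizontal and vertical lines, of which there are at most two,
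and regard each remaining line as an affine map $g$ with slope $\gamma_g\ne0$.
Replacing $A$ and $B$ by a set of size $2n$ containing both, and $\alpha$ by
$\alpha/2$, we may work in a grid $A\times A$. Implied constants are absolute
unless we say otherwise.

\subsection{Producing translations from rich lines}

\begin{lemma} \label{translation_lemma}
Let $|A|=n$, and let $L$ consist of $M$ maps with distinct slopes, each
satisfying $|A\cap gA|\ge\alpha n$. Suppose that every point lies on fewer than
$2^{-22}\alpha^{14}M$ of the lines, and put $\beta=2^{-16}\alpha^{10}$. Then
there is $t\neq0$ such that at least $\beta M$ maps $g\in L$ satisfy
$$
|\{y\in A\ :\ gy\in A,\ \ y+t/\gamma_g\in A\}|\ \ge\ \beta n.
$$
\end{lemma}

\noindent {\bf Proof of the Lemma.} Let $A^\circ$ be the set of $y\in A$ lying
in $gA$ for at least $\alpha M/2$ maps $g\in L$. At least $\alpha Mn/2$ pairs
$(g,x)\in L\times A$ have $gx\in A^\circ$. By Cauchy--Schwarz, at least
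$\alpha^2M^2n/4$ triples $(g,g_1,x)$ have $gx,g_1x\in A^\circ$. Putting
$y=g_1x$ and using Cauchy--Schwarz again, we get at least $\alpha^4M^3n/16$
quadruples $(g,g_1,g_2,y)\in L^3\times A$ with
$$
gg_1^{-1}y\in A^\circ,\qquad gg_2^{-1}y\in A^\circ.
$$
At most $M^2n$ of these have $g_1=g_2$, and $M>2^{22}\alpha^{-14}$. So some
pair $g_1\ne g_2$ occurs in at least $\alpha^4Mn/32$ of them. Put
$f=g_1^{-1}g_2$ and $\xi=\alpha^4/64$. Then for at least $\xi M$ maps $g$, the
conjugate $gfg^{-1}$ sends at least $\xi n$ points of $A$ into $A^\circ$.

The slope of $f$ is not $1$, so $f$ has a unique fixed point $p$. The
conjugates all have the same slope, and $gfg^{-1}$ has fixed point $gp$. Maps
with the same value of $gp$ are concurrent lines, so we have found a set
$\mathcal F$ of $D\ge1/\beta$ distinct conjugates.

For $g\in L$ and $z\in A$, let $u(g,z)$ count the $\phi\in\mathcal F$ with
$\phi z\in A\cap gA$. Then $\sum u\ge D\xi n\cdot\alpha M/2$, whence
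$$
\sum u^2\ \ge\ 4\beta D^2Mn,\qquad\text{while}\qquad
\sum u\ \le\ DMn\ \le\ \beta D^2Mn.
$$
So there are $\phi\ne\phi'$ such that $\phi z,\phi'z\in A\cap gA$ for at least
$2\beta Mn$ pairs $(g,z)$. Let $t$ be the constant $\phi'z-\phi z$. For each
such pair, $y=g^{-1}\phi z$ lies in $A$, as do $gy$ and
$y+t/\gamma_g=g^{-1}\phi'z$. The lemma follows by averaging.
\done

After rescaling $A$ we may take $t=1$. Theorem \ref{main_theorem} therefore
follows from the next proposition, applied with
$\kappa=\log(1/\beta)\asymp\log(2/\alpha)$ to the maps supplied by the lemma.

\begin{proposition} \label{main_prop}
Let $A\subset\C$ have size $n$, let $\kappa\ge1$, and let $L$ consist of $M$
affine maps with distinct nonzero slopes. Suppose that for each $g\in L$ there
is $A_g\subseteq A$ with
$$
|A_g|\ \ge\ e^{-\kappa}n,\qquad gA_g\subseteq A,\qquad
A_g+1/\gamma_g\subseteq A.
$$
Then $\log M\ll\kappa+\kappa^{1/3}(\log n)^{2/3}$.
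\end{proposition}

We trim the sets $A_g$ to a common size $a\ge e^{-\kappa}n$. We fix a small
absolute constant $\eta>0$, and put
$$
m=\log M,\qquad \theta=4\kappa/m,\qquad T=(\eta/\theta)^{1/2},
\qquad\text{so that}\quad T^2\kappa=\eta m/4.
$$
We may assume that $m/\kappa$, and hence $T$, is as large as we like in terms
of $\eta$. It then suffices to prove
\begin{equation} \label{goal}
\log n\ \gg\ Tm.
\end{equation}
The plan is to find $\gg T$ well separated scales at which $A$ has many
approximate periods, and to show that each scale adds $\gg m$ to $\log n$.

We may also assume that everything lies in a number field $K$. Indeed, consider
the $\Q$-algebra generated by $A$, the coefficients of the maps, and the
inverses of the slopes, of the differences of distinct slopes, and of the
differences of distinct elements of $A$. Its quotient by a maximal ideal is a
number field, and the hypotheses survive in the quotient.

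For a place $v$ of $K$, let $|\cdot|_v$ extend the usual absolute value of $\Q$
below it, and put $d_v=[K_v:\Q_v]/[K:\Q]$. Then $\sum_{v|\infty}d_v=1$, and
$\sum_vd_v\log|x|_v=0$ for $x\ne0$. The height
$$
h(x)\ =\ \sum_vd_v\log^+|x|_v\ =\ \frac12\sum_vd_v\bigl|\log|x|_v\bigr|
$$
gives a pseudometric $\dist(g,g')=h(\gamma_g/\gamma_{g'})$ on $L$.

\subsection{Passing to a regular measure on the lines}

Given a probability measure $\sigma$ on $L$, choose $g$ according to $\sigma$,
choose $X$ uniformly from $A_g$, and put $X'=gX$. Let $\pi_\sigma$ and
$\pi'_\sigma$ be the laws of $X$ and $X'$. We write $D(\cdot\|\cdot)$ for
relative entropy, and call $\sigma$ {\it $\vartheta$-regular} if
\begin{equation} \label{regular}
D(\pi_{\sigma'}\|\pi_\sigma)+D(\pi'_{\sigma'}\|\pi'_\sigma)\ \le\
\vartheta D(\sigma'\|\sigma)
\end{equation}
for all probability measures $\sigma'$ on $\supp\sigma$. Take
$\sigma'=(1+\eps u)\sigma$, with $u$ real of mean zero, and let $\eps\to0$.
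Treating real and imaginary parts separately, we find that every $u:L\to\C$
satisfies
\begin{equation} \label{correlation}
\operatorname{Var}\E[u(g)|X]+\operatorname{Var}\E[u(g)|X']\ \le\
\vartheta\operatorname{Var}u(g).
\end{equation}

\begin{lemma} \label{regular_lemma}
Let $\vartheta>0$, let $\tau$ be a probability measure on $L$, and let $q,q'$
be probability measures on $A$. Put
$F(\sigma)=D(\pi_\sigma\|q)+D(\pi'_\sigma\|q')$, and suppose $F(\tau)<\infty$.
Then there is a $\vartheta$-regular $\sigma$, supported in $\supp\tau$, with
$$
\vartheta D(\sigma\|\tau)\le F(\sigma)\qquad\text{and}\qquad
\vartheta\log\frac{\sigma(g)}{\tau(g)}\le F(\delta_g)\quad(g\in\supp\sigma),
$$
where $\delta_g$ is the point mass at $g$.
\end{lemma}

\noindent {\bf Proof of the Lemma.} Let $\sigma$ maximize
$\Phi(\sigma)=F(\sigma)-\vartheta D(\sigma\|\tau)$ among probability measures
on $\supp\tau$. Then $\Phi(\sigma)\ge\Phi(\tau)\ge0$, which is the first
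inequality. For $g\in\supp\sigma$ put
$$
\phi(g)\ =\ \frac1a\sum_{y\in A_g}\left(\log\frac{\pi_\sigma(y)}{q(y)}
+\log\frac{\pi'_\sigma(gy)}{q'(gy)}\right)
-\vartheta\log\frac{\sigma(g)}{\tau(g)}.
$$
For $\sigma'$ on $\supp\sigma$ we have the identity
$$
\Phi(\sigma')\ =\ \sum_g\sigma'(g)\phi(g)+D(\pi_{\sigma'}\|\pi_\sigma)
+D(\pi'_{\sigma'}\|\pi'_\sigma)-\vartheta D(\sigma'\|\sigma).
$$
The last three terms vanish to second order at $\sigma'=\sigma$, so maximality
forces $\phi$ to be constant, equal to $\Phi(\sigma)$. The identity now gives
(\ref{regular}). Taking $\sigma'=\delta_g$ in it also gives
$F(\delta_g)-\vartheta\log(\sigma(g)/\tau(g))\ge\phi(g)\ge0$.
\done

Apply the lemma with $\vartheta=\theta$ and with $\tau,q,q'$ uniform. Since
$F(\delta_g)\le2\kappa$, we obtain a $\theta$-regular measure $\nu$ with
\begin{equation} \label{atoms}
\nu(g)\ \le\ e^{2\kappa/\theta}/M\ =\ M^{-1/2}\qquad(g\in L).
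\end{equation}
We fix this $\nu$ and write $\pi=\pi_\nu$.

Now let $0<p\le1$, and let $\tau\le(2/p)\nu$ be a probability measure. Apply
the lemma again, with $q=\pi_\nu$, $q'=\pi'_\nu$ and
$\vartheta=\theta(1+50\log(2/p))$. The resulting $\sigma$ satisfies
$$
\vartheta D(\sigma\|\tau)\ \le\ F(\sigma)\ \le\ \theta D(\sigma\|\nu)\ \le\
\theta\bigl(D(\sigma\|\tau)+\log(2/p)\bigr).
$$
Thus $D(\sigma\|\tau)\le1/50$. By Pinsker's inequality, we have found a
$\vartheta$-regular $\sigma$ on $\supp\tau$ with
\begin{equation} \label{nearby}
\max_{S\subseteq L}|\sigma(S)-\tau(S)|\ \le\ 1/10,\qquad
D(\pi_\sigma\|\pi)\ \le\ \vartheta.
\end{equation}
We shall also use the standard bound
$(\sqrt{q(S)}-\sqrt{q'(S)})^2\le D(q\|q')$, in the form
\begin{equation} \label{hellinger}
q(S)\le2q'(S)+2D(q\|q'),\qquad q'(S)\le2q(S)+2D(q\|q').
\end{equation}

\subsection{The sequence $\lambda_i$}

Each $\sigma$ defines a stationary walk on $A$, as follows. Choose $X_0$ with
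law $\pi_\sigma$. Given the past, choose $(g_i,X_i')$ from the law of $(g,X')$
conditioned on $X=X_{i-1}$, and then $(g_i',X_i)$ from the law of $(g,X)$
conditioned on $X'=X_i'$. Thus $X_i$ is the image of $X_0$ under the map
\begin{equation} \label{partial}
(g_i')^{-1}g_i\cdots(g_1')^{-1}g_1,
\end{equation}
whose slope we call $\lambda_i$, with $\lambda_0=1$. When $\sigma$ is regular,
these slopes spread out at least diffusively. Put $p_0=1/2400$.

\begin{lemma} \label{spread_lemma}
Let $\sigma$ be $\vartheta$-regular, and let $k\ge1$ satisfy
$k\vartheta\le1/2$. Suppose that $\supp\sigma$ has diameter at most $r>0$, and
that the mean distance $\bar r$ between two independent samples from $\sigma$
is at least $r/30$. Then
$$
\P\bigl(h(\lambda_k)\ge10^{-4}\sqrt k\,r\bigr)\ \ge\ p_0.
$$
\end{lemma}

\noindent {\bf Proof of the Lemma.} Let $\chi$ be a unitary character of
$K^\times$. Put $z=\chi(\gamma_g)$, $b=\E z$ and
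$V=\operatorname{Var}z=1-|b|^2$. Define a contraction
$\mathcal T:L^2(\pi_\sigma)\to L^2(\pi'_\sigma)$ by
$\mathcal Tf=\E[\bar zf(X)|X']$. Its adjoint is
$\mathcal T^*f'=\E[zf'(X')|X]$, and
$$
\E\chi(\lambda_k)\ =\ \langle(\mathcal T^*\mathcal T)^k1,1\rangle.
$$
By (\ref{correlation}), $\mathcal T^*1=b+e$ and $\mathcal T1=\bar b+e'$, where
$e,e'$ have mean zero and $\|e\|^2+\|e'\|^2\le\vartheta V$. Let $\xi\in[0,1]$
be distributed according to the spectral measure of
$I-\mathcal T^*\mathcal T$ at the vector $1$. Then
$$
\E\xi=V-\|e'\|^2\in[V/2,V],\qquad
\E\xi^2=\|V-\bar be-\mathcal T^*e'\|^2\le2V^2+4\vartheta V.
$$
Using $(1-\xi)^k\le1/(1+k\xi)$ and Cauchy--Schwarz, we get
\begin{equation} \label{one_frequency}
1-\E\chi(\lambda_k)\ \ge\ \E\frac{k\xi}{1+k\xi}\ \ge\
\frac{k(\E\xi)^2}{\E\xi+k\E\xi^2}\ \ge\ \frac{\min(kV,1)}{20}.
\end{equation}
(If $V=0$, the outer inequality is trivial.)

Apply this to the characters $\chi(x)=|x|_v^{i\omega}$, $\omega>0$, and write
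$V=V(v,\omega)$. Let $\mathfrak m$ be the measure on pairs $(v,\omega)$ given
by $d_v\,d\omega/\omega^2$, divided by
$2\int_0^\infty(1-\cos\omega)\,d\omega/\omega^2$. Then
$$
h(x)=\int(1-\operatorname{Re}\chi(x))\,d\mathfrak m,\qquad
\bar r=\int V\,d\mathfrak m.
$$
Put $S=\{V\ge1/k\}$, a set of finite measure. Since
$1-\cos j\omega\le j^2(1-\cos\omega)$ for integers $j$, we have
$V(v,\omega/j)\ge V(v,\omega)/j^2$. For $t\ge1/k$ and
$j=\lfloor\sqrt{kt}\rfloor$, the map $\omega\mapsto\omega/j$ therefore sends
$\{V\ge t\}$ into $S$, and it multiplies $\mathfrak m$ by $j$. Hence
$\mathfrak m\{V\ge t\}\le2\mathfrak m(S)/\sqrt{kt}$, and integration over
$t\le1$ gives
$$
\bar r\ \le\ \int\min(V,1/k)\,d\mathfrak m\ +\ 4\mathfrak m(S)/\sqrt k.
$$

If the first term is at least $\bar r/2$, then (\ref{one_frequency}) gives
$\E h(\lambda_k)\ge k\bar r/40$. As $h(\lambda_k)\le kr$ always, we get
$h(\lambda_k)\ge k\bar r/80$ with probability at least $\bar r/(80r)\ge p_0$.

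Otherwise $\mathfrak m(S)\ge\sqrt k\,\bar r/8$. The random variable
$\int_S(1-\operatorname{Re}\chi(\lambda_k))\,d\mathfrak m$ is at most
$h(\lambda_k)$, lies in $[0,2\mathfrak m(S)]$, and has mean at least
$\mathfrak m(S)/20$. So it is at least $\mathfrak m(S)/40\ge\sqrt k\,r/9600$
with probability at least $1/80$.
\done

\subsubsection{Extracting separated scales}

Given $\mu_1,\dots,\mu_s\in K^\times$ and a number $W\ge1$, put
$$
W_{i,v}\ =\ \begin{cases}
(W^2+|\mu_1|_v^2+\cdots+|\mu_i|_v^2)^{1/2}, & v\mid\infty;\\
\max(1,|\mu_1|_v,\dots,|\mu_i|_v), & v\nmid\infty,\end{cases}
\qquad c_{i,v}=\log\frac{W_{i,v}}{W_{i-1,v}}.
$$
We call the sequence {\it $\Delta$-ascending} if, for some $W$, every
{\it increment} $\sum_vd_vc_{i,v}$ is at least $\Delta$. Repeated terms are
allowed.

\begin{lemma} \label{ascending_lemma}
Let $\Delta>0$, and let $\Sigma\subset K^\times$ be a finite set containing
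$1$. For $j\ge0$, let $R_j$ be the largest height of an element joined to $1$
by a path in $\Sigma$ whose consecutive ratios have height at most $2^j\Delta$.
Then the greatest length $s$ of a $\Delta$-ascending sequence in $\Sigma$
satisfies
$$
s+1\ \ge\ \frac1{4\Delta}\qquad\text{and}\qquad
s+1\ \ge\ \frac1{12}\sum_{j\ge0}\frac{R_j}{2^j\Delta}.
$$
\end{lemma}

\noindent {\bf Proof of the Lemma.} For $W=1$, the sequence $1,1,\dots$ has
$i$th increment $\frac12\log(1+1/i)\ge1/(4i)$. This gives the first bound.

For the second, take $W^2=1+1/\Delta$ and build a sequence greedily. At any
moment, let $W_v$ denote the current value of $W_{i,v}$, let $E$ be the sum of
the increments so far, and let $I(\mu)$ be the increment that appending $\mu$
would produce. Call $\mu$ {\it covered} if $I(\mu)<\Delta$. The element $1$ is
covered at the outset, covered elements stay covered, and an element becomes
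covered once it has been appended often enough. Moreover
$I(\mu)\le I(\mu')+h(\mu/\mu')$, because each local term is a nondecreasing
$1$-Lipschitz function of $\log|\mu|_v$.

We first check that a covered $\mu$ satisfies
\begin{equation} \label{covered}
h(\mu)\ \le\ E+\Delta+1.
\end{equation}
At a finite place, $\log^+|\mu|_v\le\log W_v+\log^+(|\mu|_v/W_v)$. At an
infinite place, with $y_v=|\mu|_v^2/W_v^2$,
\begin{align*}
\log^+|\mu|_v\ &\le\ \log(W_v/W)+\tfrac12\log(1+y_v+y_v/\Delta)\\
&\le\ \log(W_v/W)+\tfrac12\log(1+y_v)
+\tfrac12\log\bigl(1+\Delta^{-1}\log(1+y_v)\bigr).
\end{align*}
Sum with weights $d_v$. By Jensen's inequality the last terms contribute at
most $\frac12\log3$, and the others contribute $E+I(\mu)$. This proves
(\ref{covered}).

We now proceed in stages $j=0,1,\dots$. In stage $j$, as long as there are an
uncovered $\mu\in\Sigma$ and a covered $\mu'\in\Sigma$ with
$h(\mu/\mu')\le2^j\Delta$, we append $\mu$. Its increment lies between $\Delta$
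and $2^{j+1}\Delta$. Let $E_j$ be the value of $E$ at the end of stage $j$,
with $E_{-1}=0$. Then $E_j\ge R_j-\Delta-1$ by (\ref{covered}), and so
$$
s\ \ge\ \sum_j\frac{E_j-E_{j-1}}{2^{j+1}\Delta}\ =\
\sum_j\frac{E_j}{2^{j+2}\Delta}\ \ge\
\frac14\sum_j\frac{R_j}{2^j\Delta}-\frac12-\frac1{2\Delta}.
$$
Since $1/(2\Delta)\le2(s+1)$, the second bound follows.
\done

\subsubsection{Realizing the scales on one large set}

Let $L_0$ be a closed ball in $L$, with centre $g_0\in L$, whose radius
$\rho_0$ is least possible subject to $\nu(L_0)\ge1/4$. Put
$\rho=\max(\rho_0,1/T)$. Call $y\in A$ {\it good} if
$$
\nu\{g\in L_0\ :\ y\in A_g\}\ \ge\ \eps_1:=\theta e^{-\kappa},
$$
and {\it bad} otherwise. Let $\nu_0$ be $\nu$ conditioned on $L_0$. A bad point
has $\pi_{\nu_0}$-measure less than $4\eps_1/a\le4\theta/n$, and
$D(\pi_{\nu_0}\|\pi)\le\theta\log4$ by (\ref{regular}). So (\ref{hellinger})
gives
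\begin{equation} \label{bad}
\pi(\text{bad points})\ \le\ 11\theta.
\end{equation}

\noindent {\bf Claim.} Let $C_0\ge4$ be a constant. There are a set
$P\subseteq A$ and affine maps $f_1,\dots,f_s$, with $T/C_0\ll s\le T$, such
that
\bigskip

$\bullet$ $|P|\ge ne^{-O(T^2\kappa)}$;

$\bullet$ every point of every $f_iP$ is a good point of $A$; and,

$\bullet$ the reciprocals $\mu_i$ of the slopes of the $f_i$ form a
$C_0\rho$-ascending sequence.
\bigskip

\noindent {\bf Proof of the claim.} Note that $|P|\ge a\pi(P)$ for every
$P\subseteq A$. If $\rho=1/T$, we take $P$ to be the set of good points and
every $f_i$ to be the identity, and use the first bound of Lemma
\ref{ascending_lemma}. So assume $\rho=\rho_0$.

Since distances in $L$ may occupy many different scales, we split $L$ into the
shells
$$
S_0=\{\dist(g,g_0)\le2\rho\},\qquad
S_j=\{2^j\rho<\dist(g,g_0)\le2^{j+1}\rho\}\quad(j\ge1),
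$$
and form {\it blocks}. If $\nu(S_0)\ge1/2$, the only block is $S_0$, and we
call it {\it heavy}. Otherwise, each $S_j$ with $j\ge1$ and $\nu(S_j)\ge1/T$ is
a heavy block. The other shells with $j\geq1$ are then gathered into
{\it light} blocks of measure between $1/T$ and $2/T$, and a remainder of
measure less than $1/T$ is discarded. In either case there are at most $T$
blocks, of total measure at least $1/3$.

Fix a block $I$, and let $p=\nu(I)$. If $I=S_0$, let $\tau$ be $\nu$
conditioned on $I$. Otherwise let $\tau$ be the average of that conditioned
measure and $\nu_0$. Then $\tau\le(2/p)\nu$, so there is a $\vartheta$-regular
$\sigma$ as in (\ref{nearby}). We run its walk for $k$ steps, where
$k=\lceil(Tp)^2\rceil$ if $I$ is heavy and $k=1$ if $I$ is light. Thus
$$
k\le2T^2p^2,\qquad k\vartheta\le2\eta p^2(1+50\log(2/p))\le72\eta.
$$
We assert that, with probability at least $p_0$, there is a shell
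$S_j\subseteq I$ such that
\begin{equation} \label{far}
h(\lambda_i/\lambda_{i-1})\le2^{j+2}\rho\quad(1\le i\le k),\qquad
h(\lambda_k)\ge10^{-4}\,Tp\,2^j\rho.
\end{equation}

Suppose first that $I=S_j$ is heavy. Then $\supp\sigma$ has diameter at most
$r=2^{j+2}\rho$. Two independent samples from $\tau$ are at distance at least
$r/8$ with probability at least $1/2$. For $j\ge1$ this happens whenever one
lies in $L_0$ and the other in $S_j$. For $j=0$ it holds because every open
ball of radius $\rho_0$ has $\nu$-measure less than $1/4$. By (\ref{nearby}),
the corresponding probability for $\sigma$ is at least $3/10$. So
$\bar r\ge r/30$, and Lemma \ref{spread_lemma} applies.

If $I$ is light, then (\ref{far}) holds whenever $g_1\in I$ and $g_1'\in L_0$.
By (\ref{correlation}) and (\ref{nearby}), this has probability
$$
\E\bigl[\P(g\in I|X')\,\P(g\in L_0|X')\bigr]\ \ge\ (2/5)^2-\vartheta/4\ \ge\ p_0.
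$$
This proves the assertion.

We impose two more conditions. The first is that $X_0,\dots,X_k$ are all good.
By (\ref{nearby}), (\ref{hellinger}) and (\ref{bad}), this fails with
probability at most $24(k+1)\vartheta$, which is at most $p_0/4$ when $\eta$ is
small. For the second, note that the probability of the observed word
$(g_1,g_1',\dots,g_k,g_k')$, given $X_0$, is its $\sigma^{\otimes2k}$-measure
multiplied by
$$
\prod_{i=1}^k\frac1{a\pi_\sigma(X_{i-1})}\cdot\frac1{a\pi'_\sigma(X_i')}.
$$
We require this product to be at most $\exp(16k\kappa/p_0)$. Since
$\E[1/(n\pi_\sigma(X))]\le1$, and likewise for $X'$, the $\log^+$ of each of
the $2k$ factors has mean at most $\kappa+1\le2\kappa$. So the second condition
also fails with probability at most $p_0/4$.

Say that a word {\it succeeds from $y$} if it can occur when $X_0=y$, and then
(\ref{far}) and both extra conditions hold. Success has probability at least
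$p_0/2$. Let $Y_I$ be the set of $y$ from which it has conditional probability
at least $p_0/4$. Then $\pi_\sigma(Y_I)\ge p_0/4$, and so $\pi(Y_I)\ge p_0/10$
by (\ref{hellinger}). For each $y\in Y_I$, the words that succeed from $y$ have
$\sigma^{\otimes2k}$-measure $e^{-O(k\kappa)}$.

We now combine the blocks. If $y$ has law $\pi$, the sum of $\nu(I)$ over the
blocks with $y\in Y_I$ has mean at least $p_0/30$. So it is at least $p_0/60$
with probability at least $p_0/60$. By the pigeonhole principle there is a
collection $\mathcal I$ of blocks with
$$
\sum_{I\in\mathcal I}\nu(I)\ \gg\ 1,\qquad
\pi\Bigl(\bigcap_{I\in\mathcal I}Y_I\Bigr)\ \gg\ 2^{-T}.
$$
For each $I\in\mathcal I$, choose a word independently from the corresponding
measure $\sigma^{\otimes2k}$. The numbers $k$ sum to at most $2T^2$. So, for
some choice, the set $P$ of points from which all the chosen words succeed has
$\pi(P)\ge e^{-O(T^2\kappa)}$.

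Each map (\ref{partial}) belonging to a chosen word, the identity included,
sends $P$ to good points. Let $\Sigma$ be the set of reciprocals of the slopes
of these maps, and apply Lemma \ref{ascending_lemma} with $\Delta=C_0\rho$.
Different blocks give different indices $j$ in (\ref{far}), so
$$
\sum_j\frac{R_j}{2^j\Delta}\ \gg\ \frac T{C_0}\sum_{I\in\mathcal I}\nu(I)\
\gg\ \frac T{C_0}.
$$
The lemma supplies the sequence, which we truncate if it is longer than $T$.
\done

\subsection{A decoding lemma}

The next lemma says that when the coefficients ascend, a sum reveals most of
the information in its last term. We write $H$ for Shannon entropy.

\begin{lemma} \label{decoding_lemma}
There is an absolute constant $C_0\ge4$ with the following property. Let
$Q\ge100$ and $\rho\ge(1+\log Q)/Q$. Let $\mu_1,\dots,\mu_s$ be
$C_0\rho$-ascending, and let $\Gamma\subset K^\times$ be a finite set of
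elements of height at most $\rho$. Let $x_1,\dots,x_s$ be random elements of
$\Gamma$ such that, conditionally on $x_1,\dots,x_{i-1}$, the variable $x_i$
takes no value with probability more than $1/(100Q)$. Put
$Z_i=\mu_1x_1+\cdots+\mu_ix_i$. Then
$$
\sum_{i=1}^sH(x_i|Z_i)\ \le\ s\left(\tfrac15\log|\Gamma|+\log(100Q)+1\right).
$$
\end{lemma}

The proof rests on the product formula, through the following fact. At each
infinite place we fix an embedding of $K$ in $\C$, and put $\tilde x=x$ if
$|x|\le1$ and $\tilde x=1/\bar x$ otherwise.

\begin{lemma} \label{potential_lemma}
With $Q,\rho,\Gamma$ as above, let $x,x'$ be independent elements of $\Gamma$
with a common law whose atoms are at most $1/Q$. Then there are numbers
$e_v\ge0$ with $\sum_vd_ve_v\le3\rho$ and
\begin{align}
e_v\ &\ge\ \E\bigl[1_{x\ne x'}\log^+(1/|x-x'|_v)\bigr]-1_{v|\infty}\log2
&&\text{for all }v, \label{close}\\
e_v\ &\ge\ \tfrac12|\E\tilde x|^2&&\text{for }v\mid\infty. \label{bias}
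\end{align}
\end{lemma}

\noindent {\bf Proof of the Lemma.} Put
$$
\delta_v=\frac{|x-x'|_v}{\max(1,|x|_v)\max(1,|x'|_v)},\qquad
e_v=\E\bigl[1_{x\ne x'}\log(1/\delta_v)\bigr]+1_{v|\infty}\frac{1+\log Q}Q.
$$
For $x\neq x'$, the product formula gives
$\sum_vd_v\log(1/\delta_v)=h(x)+h(x')$, so $\sum_vd_ve_v\le3\rho$. We have
$\delta_v\le|x-x'|_v$. Also $\delta_v\le1$ at finite places and $\delta_v\le2$
at infinite ones. This gives (\ref{close}), and $e_v\geq0$ at finite places.

At an infinite place, put $w=\tilde x\,\overline{\tilde x'}$ and $r=1-1/Q$.
Then $\delta_v\le|1-w|\le r^{-1/2}|1-rw|$. For the first inequality, use
$|z-z'|\le|1-z\overline{z'}|$ on the unit disc if $x,x'$ lie on the same side
of the unit circle; otherwise it is an equality. The second follows from
$|1-rw|^2-r|1-w|^2=(1-r)(1-r|w|^2)$. Now
$$
\E\log\frac1{|1-rw|}\ =\ \sum_{l\ge1}\frac{r^l}l|\E\tilde x^l|^2\ \ge\
\tfrac12|\E\tilde x|^2.
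$$
The event $x=x'$ contributes at most $(\log Q)/Q$ to the left side, and
$\frac12\log r\ge-1/Q$. This proves (\ref{bias}).
\done

\subsubsection{Proof of Lemma \ref{decoding_lemma}}

We begin by showing that $Z_{i-1}$ is seldom much larger than $W_{i-1,v}$.
While a place $v$ is fixed, we drop it from the notation.

For finite $v$, let $N_{i,v}$ be the event $|Z_{i-1}|>W_{i-1}e^{c_i/2}$. If it
occurs, then $W_j|x_j|>W_{i-1}e^{c_i/2}$ for some $j<i$. So the first half of
the interval $[\log W_{i-1},\log W_i]$ lies in
$[\log W_j,\ \log W_j+\log^+|x_j|]$. These half-intervals do not overlap, and
hence
\begin{equation} \label{noise_finite}
\sum_ic_i1_{N_{i,v}}\ \le\ 2\sum_j\log^+|x_j|.
\end{equation}

For infinite $v$, put
$$
b_j=\E[\tilde x_j|x_1,\dots,x_{j-1}],\qquad a_j=|b_j|+|x_j-\tilde x_j|,\qquad
u_i=\frac1{W_i}\sum_{j\le i}|\mu_j|a_j,
$$
and let $N_{i,v}$ be the event $u_{i-1}>e^{c_i/2}$. We have $u_0=0$ and
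$u_i=u_{i-1}e^{-c_i}+a_i(1-e^{-2c_i})^{1/2}$. Since
$e^{-c}+\frac12(1-e^{-2c})\le1$, Cauchy--Schwarz gives
$u_i^2\le u_{i-1}^2e^{-c_i}+2a_i^2$, and so
$$
1+u_i^2\ \le\ (1+u_{i-1}^2e^{-c_i})(1+2a_i^2).
$$
Taking logarithms and summing, we get
$$
\sum_i\int_0^{c_i}\frac{u_{i-1}^2e^{-t}}{1+u_{i-1}^2e^{-t}}\,dt\ =\
\sum_i\log\frac{1+u_{i-1}^2}{1+u_{i-1}^2e^{-c_i}}\ \le\ \sum_j\log(1+2a_j^2).
$$
On $N_{i,v}$ the integrand is at least $1/2$. Also
$|x-\tilde x|=\max(0,|x|-1/|x|)$. Therefore
\begin{equation} \label{noise_infinite}
\sum_ic_i1_{N_{i,v}}\ \ll\ \sum_j\bigl(|b_j|^2+\log^+|x_j|\bigr).
\end{equation}
Combine (\ref{noise_finite}) and (\ref{noise_infinite}), and apply (\ref{bias})
to the conditional laws of the $x_j$. This yields
\begin{equation} \label{noise}
\sum_i\sum_vd_vc_{i,v}\P(N_{i,v})\ \ll\ s\rho.
\end{equation}

Let $G_{i,v}$ be the event that $|Z_{i-1}|\le101W_{i-1}e^{c_i/2}$ if $v$ is
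infinite, and the complement of $N_{i,v}$ if $v$ is finite. At an infinite
place, $Z_{i-1}$ differs by at most $u_{i-1}W_{i-1}$ from
$\sum_{j<i}\mu_j(\tilde x_j-b_j)$. The latter is a sum of martingale
differences, with second moment at most $W_{i-1}^2$. So in both cases
\begin{equation} \label{G_bound}
\P(G_{i,v}\text{ fails})\ \le\ \P(N_{i,v})+10^{-4}.
\end{equation}

Next, let $E_i$ be the event that the value taken by $x_i$ has conditional
probability at most $1/(100Q)$ given $Z_i$. Call $i$ {\it exceptional} if
$\P(E_i)\ge1/10$. We will show that every exceptional $i$ satisfies
\begin{equation} \label{exceptional}
\sum_vd_vc_{i,v}\ \ll\ \rho+\sum_vd_vc_{i,v}\P(N_{i,v}).
\end{equation}

Fix such an $i$, and write $Z,Z',x,\mu$ for $Z_{i-1},Z_i,x_i,\mu_i$. We shrink
$E_i$ repeatedly: whenever the remaining event has conditional probability less
than $1/100$ given some value of $Z$, or some value of $Z'$, we delete its part
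having that value. At most $2/100$ is lost in all, so an event of probability
at least $1/20$ survives. Let $\P_*$ and $\E_*$ refer to conditioning on this
event. Under $\P_*$, the laws of $x$ given $Z$, and of $x$ given $Z'$, all have
atoms at most $1/Q$.

Apply Lemma \ref{potential_lemma} to these laws. Let $e_v$ be the
$\E_*$-average of the resulting numbers for $x$ given $Z$, plus that for $x$
given $Z'$. Put $\ell_v=\E_*|\log|x|_v|$. Then $\sum_vd_v(e_v+\ell_v)\le8\rho$,
so for (\ref{exceptional}) it is enough to prove, for each $v$, that
\begin{equation} \label{local}
c\ \ll\ e_v+\ell_v+c\,\P(N_{i,v}),\qquad\text{where }c=c_{i,v}.
\end{equation}
We may assume $c>0$ and $\P(N_{i,v})\le10^{-3}$. Then (\ref{G_bound}) shows
that $G_{i,v}$ fails with $\P_*$-probability at most $1/40$. There are two
cases.
\bigskip

$\bullet$ Suppose that $v$ is finite, or that $c\ge40$. Under $\P_*$, take two
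copies $(Z^{(1)},x^{(1)})$ and $(Z^{(2)},x^{(2)})$ of $(Z,x)$ that are
conditionally independent given $Z'$. With probability at least $9/10$, both
satisfy $G_{i,v}$ and $x^{(1)}\ne x^{(2)}$. We have
$\mu(x^{(1)}-x^{(2)})=Z^{(2)}-Z^{(1)}$. At a finite place $|\mu|=W_{i-1}e^c$,
so on this event $|x^{(1)}-x^{(2)}|\le e^{-c/2}$. At an infinite place
$|\mu|\ge W_{i-1}e^c/2$, so $|x^{(1)}-x^{(2)}|\le404e^{-c/2}$. Either way,
(\ref{close}) gives $e_v\ge c/4$.
\bigskip

$\bullet$ Suppose that $v$ is infinite and $c<40$. We may assume
$\ell_v\le1/100$. Then, with $\P_*$-probability at least $9/10$, the event
$G_{i,v}$ holds and $1/2\le|x|\le2$. In that event both $Z$ and $Z'$ lie in the
disc of radius $103W_i$ about $0$. Let $\psi$ be the nearest-point projection
of $\C$ onto this disc. Since $\mu\tilde x$ is a positive multiple of $Z'-Z$,
and projection onto a convex set is monotone, the quantity
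$$
J\ =\ \operatorname{Re}\bigl((\psi(Z')-\psi(Z))\,\overline{\mu\tilde x}\bigr)
$$
is never negative. On the event just described it equals
$|\mu|^2|x||\tilde x|\ge|\mu|^2/4$. Hence, by (\ref{bias}),
$$
\frac{|\mu|^2}5\ \le\ \E_*J\ \le\ 103W_i|\mu|\,
\E_*\Bigl(|\E_*[\tilde x|Z']|+|\E_*[\tilde x|Z]|\Bigr)\ \le\
206W_i|\mu|\sqrt{e_v}.
$$
It follows that $e_v\gg|\mu|^2/W_i^2=1-e^{-2c}\gg c$.
\bigskip

This proves (\ref{local}), and so (\ref{exceptional}). The left side of
(\ref{exceptional}) is at least $C_0\rho$. Summing over the exceptional $i$ and
using (\ref{noise}), we see that there are $O(s/C_0)$ of them, hence at most
$s/10$ for a suitable $C_0$. For these we use $H(x_i|Z_i)\le\log|\Gamma|$.

For any other $i$, let $q$ be the conditional probability, given $Z_i$, of the
value taken by $x_i$. Off $E_i$ we have $\log(1/q)\le\log(100Q)$. On $E_i$ we
use $\log(1/q)\le\log|\Gamma|+1/(q|\Gamma|)$, where the last term has mean at
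most $1$. Thus
$$
H(x_i|Z_i)\ =\ \E\log(1/q)\ \le\ \tfrac1{10}\log|\Gamma|+\log(100Q)+1,
$$
and the lemma follows.
\done

\subsection{Conclusion of the proof}

Apply the Claim with the constant $C_0$ of Lemma \ref{decoding_lemma}. Let
$$
\Gamma=\{\gamma_{g_0}/\gamma_g\ :\ g\in L_0\},\qquad P'=\gamma_{g_0}P,\qquad
A_i=\gamma_{g_0}f_i^{-1}A.
$$
The elements of $\Gamma$ have height at most $\rho$. As the slopes are
distinct, we may give $x=\gamma_{g_0}/\gamma_g$ the weight $\nu(g)$.

For each $i$, form a bipartite graph between $P'$ and $A_i$, joining $y$ to
$y+\mu_ix$ whenever $x\in\Gamma$ and $y+\mu_ix\in A_i$. This edge gets the
weight of $x$. If $y\in P$ and $f_iy\in A_g$, then $f_iy+1/\gamma_g\in A$, that
is, $y+\mu_i/\gamma_g\in f_i^{-1}A$. Since $f_iy$ is good, every vertex of $P'$
therefore has weighted degree at least $\eps_1$ in each of the $s$ graphs.

Put $\eps_2=\eps_1|P|/(4sn)$. Repeatedly delete any vertex of any $A_i$ whose
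degree is below $\eps_2$, and any vertex of $P'$ whose degree in some graph is
below $\eps_1/2$. Deletions of the first kind destroy edges of total weight at
most $\eps_1|P|/4$, so at most half of $P'$ is deleted. Fix a surviving
$Y_0\in P'$.

We now take a random walk in what remains. At step $i$ we move from $Y_{i-1}$
along an edge of the $i$th graph to $Y_{i-1}+\mu_ix_i$, and then back along an
edge of the same graph to
$$
Y_i\ =\ Y_{i-1}+\mu_ix_i-\mu_ix_i'\ \in\ P'.
$$
Each edge is chosen with probability proportional to its weight. Let $Z_i$ be
as in Lemma \ref{decoding_lemma}, and let $\mathbf x_i'=(x_1',\dots,x_i')$.

By (\ref{atoms}), the law of $x_i$ given the past has atoms at most
$2M^{-1/2}/\eps_1$. So Lemma \ref{decoding_lemma} applies with $Q=T^2$.
Moreover, by the chain rule,
\begin{align*}
H(Z_i|\mathbf x'_{i-1})-H(Z_{i-1}|\mathbf x'_{i-1})\ &=\
H(x_i|Z_{i-1},\mathbf x'_{i-1})-H(x_i|Z_i,\mathbf x'_{i-1})\\
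&\ge\ m/2-\log(2/\eps_1)-H(x_i|Z_i).
\end{align*}
Given $Z_i$ and $\mathbf x'_{i-1}$, the law of $x_i'$ is $\nu$ conditioned on a
set of measure at least $\eps_2$, so its entropy relative to $\nu$ is at most
$\log(1/\eps_2)$. This bounds the conditional mutual information between $x_i'$
and $Z_i$, and so
$$
H(Z_i|\mathbf x'_i)\ \ge\ H(Z_i|\mathbf x'_{i-1})-\log(1/\eps_2).
$$
Finally, $H(Z_s|\mathbf x'_s)=H(Y_s|\mathbf x'_s)\le\log n$. Adding up, and
using Lemma \ref{decoding_lemma} with $|\Gamma|\le M$, we obtain
$$
\log n\ \ge\ s\left(\frac m2-\frac m5-\log\frac{200T^2}{\eps_1\eps_2}-1\right)
\ \ge\ s\left(\frac{3m}{10}-O(T^2\kappa+\log m)\right).
$$
Recall that $T^2\kappa=\eta m/4$. For $\eta$ small and $m$ large, the right
side is at least $sm/10\gg Tm$. This is (\ref{goal}), so Proposition
\ref{main_prop} and Theorem \ref{main_theorem} are proved.
\done

\section{Proof of the lower bound}

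\subsection{The number fields}

By the Golod--Shafarevich theorem, some real quadratic field has an infinite
$2$-class field tower, unramified at all places including the infinite ones
(see \cite{roquette}). An infinite pro-$2$ group has open subgroups of every
index $2^j$. So for every power of two $d\ge2$ there is a totally real field
$K\subset\R$ of degree $d$ with discriminant $\Delta_K\le e^{O(d)}$.

Let $\mathcal B(Y)$ be the set of integers of $K$ all of whose conjugates have
absolute value at most $Y$. Let $\mathcal U$ be the group of positive units,
and let $\Log:\mathcal U\to\R^d$ be the injective map $(\log|\cdot|_v)_v$. We
use the following facts from \cite[Section 3]{BSSZ}. For $Y\ge1$,
$$
Y^d\Delta_K^{-1/2}\ \le\ |\mathcal B(Y)|\ \le\ (2Y+1)^d,
$$
and at least $\frac12Y^{d-1}d^{-1/2}\Delta_K^{-1}$ elements $u\in\mathcal U$
have $\|\Log u\|_\infty\le Y$. Hence there is an absolute constant $S\ge1$ such
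that each of
$$
U_0=\{u\in\mathcal U\ :\ \|\Log u\|_\infty\le S\},\qquad V=\mathcal B(S)
$$
has at least $e^{2d}$ elements. Let $T\ge5S$ be a parameter.

\subsection{Two nearly invariant sets}

Let $\phi(t)=\prod_v\cos(\pi t_v/2T)$ on $[-T,T]^d$, and let $\phi=0$
elsewhere. If $\phi_1$ is one factor, then
$\|\phi_1-\phi_1(\cdot+z)\|_2\le|z|\,\|\phi_1'\|_2=(\pi|z|/2T)\|\phi_1\|_2$.
Writing $\phi_u=\phi(\cdot+\Log u)$, we deduce for $u\in U_0$ that
$$
\frac{\langle\phi,\phi_u\rangle}{\|\phi\|_2^2}\ \ge\
\left(1-\frac{\pi^2S^2}{8T^2}\right)^d\ \ge\ \zeta:=e^{-3S^2d/T^2}.
$$
Since $\int|\phi^2-\phi_u^2|\le\|\phi-\phi_u\|_2\|\phi+\phi_u\|_2$, it follows
that
$$
\int\min(\phi^2,\phi_u^2)\ \ge\ \omega\int\phi^2,\qquad
\omega:=1-\sqrt{1-\zeta^2}\ \ge\ \zeta^2/2.
$$

For $t\in\R^d$ and $z>0$, let
$\Omega=\{\lambda\in\mathcal U:\phi(t+\Log\lambda)^2>z\}$. Integrate over $z$,
and over $t$ in a fundamental domain for $\Log\mathcal U$ in $\R^d$. The
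integral of $|\Omega|$ is $\int\phi^2$, and that of $|\Omega\cap u^{-1}\Omega|$
is $\int\min(\phi^2,\phi_u^2)$. So for some $t$ and $z$ the set $\Omega$ is
nonempty, and $|\Omega\cap u^{-1}\Omega|$ is at least $\omega|\Omega|$ on
average over $u\in U_0$. Consequently
\begin{equation} \label{mult_invariance}
|\Omega\cap u^{-1}\Omega|\ \ge\ \omega^2|\Omega|
\end{equation}
for at least $\omega|U_0|/2\ge e^d$ elements $u\in U_0$. Let $U$ consist of
$\lfloor e^d\rfloor$ of them, so that $|V|\ge|U|^2$. After multiplying $\Omega$
by a unit we may assume $1\in\Omega$, and then $\|\Log\lambda\|_\infty\le2T$
for all $\lambda\in\Omega$. In particular $|\Omega|\le e^{O(dT)}$.

For the additive set, put $\mathcal B_j=\mathcal B(jSe^{2T})$ and
$J=\lceil T^3\rceil$. As $|\mathcal B_{J+1}|\le e^{O(dT)}$, there is
$1\le j\le J$ with
\begin{equation} \label{add_invariance}
|\mathcal B_j|\ \ge\ e^{-O(d/T^2)}|\mathcal B_{j+1}|.
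\end{equation}

\subsection{The grid}

Take a real transcendental $\xi$, and let
$$
A_\xi\ =\ \{\lambda(\xi+y)\ :\ \lambda\in\Omega,\ y\in\mathcal B_{j+1}\}.
$$
Then $|A_\xi|=|\Omega||\mathcal B_{j+1}|\le e^{C_1dT}$ for an absolute
$C_1\ge1$. Let $u\in U$ and $b\in V$. If $\lambda\in\Omega\cap u^{-1}\Omega$
and $y\in\mathcal B_j$, then $b/(u\lambda)\in\mathcal B_1$, so
$$
u\cdot\lambda(\xi+y)+b\ =\ u\lambda\bigl(\xi+y+b/(u\lambda)\bigr)\ \in\ A_\xi.
$$
By (\ref{mult_invariance}) and (\ref{add_invariance}), the map $x\mapsto ux+b$
thus keeps a proportion at least $\omega^2e^{-O(d/T^2)}$ of $A_\xi$ inside
$A_\xi$.

It remains to choose the parameters. Let $\kappa=\log(1/\alpha)$, so that
$\log2\le\kappa\le\log n$. For a large absolute constant $C_2$, take
$$
T=\left(\frac{C_2\log n}\kappa\right)^{1/3},\qquad
\frac{\log n}{4C_1T}\ <\ d\ \le\ \frac{\log n}{2C_1T},
$$
with $d$ a power of two. Then $T\ge5S$, $|A_\xi|\le\sqrt n$,
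$d\gg\Lambda(n,\alpha)$ and $d/T^2\le\kappa/C_2$.

If $C_2$ is large enough, then $\omega\ge\alpha^{1/8}$. Indeed, for
$\kappa\ge16\log2$ this follows from $\omega\ge\zeta^2/2$, while for smaller
$\kappa$ we have $\omega\to1$ uniformly as $C_2\to\infty$. The proportion above
is therefore at least $\alpha^{1/2}$ for large $C_2$.

Finally, let $A$ be the union of $\lfloor n/|A_\xi|\rfloor$ sets $A_\xi$, formed
with algebraically independent values of $\xi$ and hence disjoint, together
with arbitrary further points bringing its size to $n$. Every line $y=ux+b$
with $u\in U$ and $b\in V$ contains at least
$\alpha^{1/2}(n-\sqrt n)\ge\alpha n$ points of $A\times A$. This proves Theorem
\ref{lower_theorem}.
\done

\end{document}
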